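# Sharp Hausdorff–Young inequalities for homogeneous functions and Lorentz spaces, and the full $L_p$ Blaschke–Santaló inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp constant and all extremizers in the Hausdorff–Young inequality for homogeneous functions. This proves Busemann's inequality for $k$-intersection bodies, answering a question of Koldobsky, Paouris and Zymonopoulou, together with Yaskin's extension to real orders. It also completes the $L_p$ Blaschke–Santaló inequality to all $p>-1$, and its sine version to all $p>1-n$, with equality cases. The same method gives the exact norm of the Fourier transform from $L^{q,2}(\mathbb R^n)$ to $L^{q',2}(\mathbb R^n)$.

## 1. Introduction

We write $\widehat F(y)=\int e^{-2\pi i x\cdot y}F(x)\,dx$ and $q'=q/(q-1)$. The unit ball $B^n$ has volume $\omega_n$. Norms on $S^{n-1}$ refer to the uniform probability measure $\sigma$. A star body $K$ has a positive continuous radial function $\rho_K=1/\|\cdot\|_K$ and volume $|K|=\omega_n\int\rho_K^n\,d\sigma$. Except in Theorem D, $n\ge2$.

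### The problem and previous results

For $p>-1$, the polar $L_p$ centroid body of a star body $K$ is given by
$$\|y\|_{\Gamma_p^\circ K}=c_{n,p}\Big(\frac1{|K|}\int_K|x\cdot y|^p\,dx\Big)^{1/p}.$$
The geometric mean is used at $p=0$, and $c_{n,p}$ is chosen so that $\Gamma_p^\circ B^n=B^n$. Replacing $|x\cdot y|$ by $[x,y]=\sqrt{|x|^2|y|^2-(x\cdot y)^2}$, and normalizing in the same way, defines $\Lambda_p^\circ K$ for $p>1-n$.

Lutwak and Zhang [LZ] proved
$$|K|\,|\Gamma_p^\circ K|\le\omega_n^2 \tag{1}$$
for $p\ge1$, with equality exactly for centered ellipsoids. The limit $p\to\infty$ is the Blaschke–Santaló inequality, while the endpoint $p\to-1$ corresponds to Busemann's intersection inequality [Bu]. Huang, Li, Xi and Ye [HLXY] proved the analogue for $\Lambda_p^\circ$ when $p\ge1$.

Adamczak, Paouris, Pivovarov and Simanjuntak [APPS] proved (1) for $0\le p<1$, and for $-1<p<0$ when $n/|p|$ is an integer. Langharst, Manui and Zvavitch [LMZ] record the remaining range as open in 2026.

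For negative $p$, inequality (1) is part of a larger problem. For $0<a<n$ and $f\in L^1(S^{n-1})$, put $f_a(x)=|x|^{a-n}f(x/|x|)$. The distribution $\widehat{f_a}$ is homogeneous of degree $-a$. When it is a locally integrable function, define $T_af$ by
$$\widehat{f_a}(r\theta)=\gamma_a\,r^{-a}\,T_af(\theta),\qquad \gamma_a=\pi^{n/2-a}\frac{\Gamma(a/2)}{\Gamma((n-a)/2)}.$$
We use the following standard facts [SW, Ch. IV], [K, Ch. 3].

* On spherical harmonics of degree $j$, the operator $T_a$ is multiplication by
$$i^{-j}\,\frac{\Gamma(\frac{j+a}2)\,\Gamma(\frac{n-a}2)}{\Gamma(\frac a2)\,\Gamma(\frac{j+n-a}2)}.$$
In particular $T_a1=1$, and $T_{n/2}$ is unitary.
* For $0<a<1$, the operator $T_a$ acts on even functions by a kernel proportional to $|\theta\cdot\eta|^{-a}$.
* On even functions, $T_1$ is the Funk transform $R$, where $Rf(\theta)$ is the mean of $f$ over $S^{n-1}\cap\theta^\perp$.

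For origin-symmetric star bodies, $L=I_kK$ is the *$k$-intersection body* of $K$ if $\mathrm{vol}_k(L\cap H)=\mathrm{vol}_{n-k}(K\cap H^\perp)$ for all $k$-dimensional subspaces $H$. By [K, Theorem 4.6], this means
$$\omega_k\,\rho_L^k=\omega_{n-k}\,T_k(\rho_K^{n-k}). \tag{2}$$

Koldobsky, Paouris and Zymonopoulou [KPZ] asked whether $|I_kK|\le|I_kB^n|$ when $|K|=\omega_n$. The case $k=1$ is Busemann's inequality. For convex $I_kK$, they proved the bound up to a factor $(c\min\{\log n,k\log k\})^n$.

Yaskin [Y] observed that the inequality should reverse for $k>n/2$, and posed the question for all real orders $a$. He proved it for bodies close to the ball. For general even $f$ and $a<n/2$, he obtained
$$\|T_af\|_{n/a}\le\Big(\frac n{2a}\Big)^{a/2}\|f\|_{n/(n-a)}.$$

### New results

Our first theorem answers Yaskin's question, without any positivity or symmetry assumption.

**Theorem A.** *Let $0<a<n/2$ and let $f\in L^{n/(n-a)}(S^{n-1})$ be complex valued. Then $T_af$ exists and*
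$$\|T_af\|_{n/a}\le\|f\|_{n/(n-a)}. \tag{3}$$
*Equality holds if and only if $f(\theta)=c|M\theta|^{a-n}$ a.e., with $c\in\mathbb C$ and $M\in GL_n(\mathbb R)$.*

*For $n/2<a<n$ and $f\in L^{n/(n-a)}(S^{n-1})$, the reverse inequality holds whenever $T_af$ exists, with the same equality cases.*

For $n=2$ and even $f$, (3) is Lieb's sharp Hardy–Littlewood–Sobolev inequality on the circle [L1]. Combining Theorem A with (2) gives the following.

**Corollary B.** *Let $K$ be an origin-symmetric star body with $|K|=\omega_n$ for which $I_kK$ exists. Then $|I_kK|\le|I_kB^n|$ if $k<n/2$, and $|I_kK|\ge|I_kB^n|$ if $k>n/2$. In both cases equality holds exactly for centered ellipsoids.*

The next theorem covers every exponent for which the defining integrals converge.

**Theorem C.** *Let $K\subset\mathbb R^n$ be a star body.*

1. *For every $p>-1$, we have $|K||\Gamma_p^\circ K|\le\omega_n^2$, with equality exactly for centered ellipsoids.*
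2. *For $n\ge3$ and every $p>1-n$, we have $|K||\Lambda_p^\circ K|\le\omega_n^2$, with equality exactly for centered balls.*

For $n=2$, the body $\Lambda_p^\circ K$ is a rotation of $\Gamma_p^\circ K$.

The method also applies to arbitrary functions on $\mathbb R^n$. Let $F^\#$ be the decreasing rearrangement of $|F|$ on $(0,\infty)$, and put
$$F^*(x)=F^\#(\omega_n|x|^n),\qquad \|F\|_{q,2}^2=\int_0^\infty t^{2/q-1}F^\#(t)^2\,dt.$$
Boundedness of the Fourier transform from $L^{q,2}$ to $L^{q',2}$ is classical and follows by real interpolation; see [S] for general weights. To my knowledge, the best constant was unknown.

**Theorem D.** *For $n\ge1$ and $1<q<2$,*
$$\|\widehat F\|_{q',2}\le \Gamma\Big(1+\frac n2\Big)^{\frac1q-\frac1{q'}}\ \frac{\Gamma(\frac n{2q'})}{\Gamma(\frac n{2q})}\ \|F\|_{q,2},$$
*and the constant is best possible. Equivalently, with $\alpha=n(1/q-1/2)$,*
$$\big\||y|^{-\alpha}(\widehat F)^*\big\|_2\le C_\alpha\big\||x|^\alpha F^*\big\|_2,\qquad C_\alpha=\pi^\alpha\frac{\Gamma(\frac{n-2\alpha}4)}{\Gamma(\frac{n+2\alpha}4)}. \tag{4}$$

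Without the stars, (4) is Pitt's inequality, whose best constant is $C_\alpha$ by Herbst [H] and Beckner [B2]. Thus both weights in Pitt's inequality can be rearranged, arbitrarily and independently, with no loss in the constant.

Section 6 adds a quadratic stability estimate for Corollary B.

### The method

Our main tool is Beckner's inequality [B1]: for $1<q<2$,
$$\|\widehat F\|_{q'}\le \mathbf A_q^n\|F\|_q,\qquad \mathbf A_q=q^{1/(2q)}(q')^{-1/(2q')}. \tag{5}$$
By Lieb's theorem [L2], equality holds exactly for the *Gaussians*
$$c\exp(-\pi|Mx|^2+v\cdot x),\qquad c\in\mathbb C,\quad M\in GL_n(\mathbb R),\quad v\in\mathbb C^n.$$

We write both arguments of the Fourier pairing as superpositions of rearranged Gaussians. Inequality (5), with an exponent adapted to the two widths, is sharp for half of the resulting pairs. The other half cannot be estimated sharply one pair at a time in this way. However, its weight becomes a positive definite kernel after reflection, so Plancherel's theorem controls its total contribution exactly.

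Passing from a body $K$ to $e^{-\pi\|x\|_K^2}$ is a standard device. A different Fourier-analytic proof of the classical Blaschke–Santaló inequality is due to Bianchi and Kelly [BK].

## 2. The comparison lemma

Call $F:\mathbb R^n\to\mathbb C$ a *star Gaussian* if
$$F(r\theta)=\phi(\theta)\,e^{-\pi r^2/\rho(\theta)^2},\qquad |\phi|=1,\quad\rho\ge0,\quad\int\rho^n\,d\sigma=1,$$
where $\phi$ and $\rho$ are measurable. We set $F=0$ on rays where $\rho=0$.

Put $U(r\theta)=r/\rho(\theta)$. Polar coordinates give, for every Borel function $h\ge0$,
$$\int_{\{U<\infty\}}h(U(x))\,dx=\int_{\mathbb R^n}h(|x|)\,dx. \tag{6}$$
In particular, $\|F\|_q=q^{-n/(2q)}$.

For star Gaussians $F,G$ and $t>0$, define
$$\chi(t)=\int\widehat F(ty)G(y)\,dy,\qquad \chi_0(t)=(1+t^2)^{-n/2},\qquad D=\chi_0-\operatorname{Re}\chi.$$
Here $\chi_0$ is the value of $\chi$ when $F=G=e^{-\pi|\cdot|^2}$. The function $\chi$ is continuous. The $L^1$ bound and Plancherel's theorem give
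$$|\chi(t)|\le\min\{1,(2t)^{-n/2}\}. \tag{7}$$

**Lemma 1.**

(i) *For $0<t<1$ we have $D(t)\ge0$. If $D(t)=0$ for one such $t$, then a.e. $\phi$ is constant and $\rho(\theta)=|M\theta|^{-1}$ for some $M\in GL_n(\mathbb R)$.*

(ii) *For every real $a<n/2$,*
$$\int_0^\infty D(t)\,t^a\,\frac{dt}t\ \ge\ \int_0^1D(t)\,(t^a-t^{n-a})\,\frac{dt}t\ \ge\ 0. \tag{8}$$
*The integrals may equal $+\infty$ when $a\le0$.*

*Proof.* (i) Take $q=1+t^2\in(1,2)$, so that $t^2q'=q$. By Hölder's inequality and (5),
$$|\chi(t)|\le t^{-n/q'}\|\widehat F\|_{q'}\|G\|_q\le\Big[(t^2q')^{-1/q'}q^{-1/q}\Big]^{n/2}=q^{-n/2}=\chi_0(t). \tag{9}$$

If $D(t)=0$, then $F$ gives equality in (5), so $F(x)=c\exp(-\pi|Mx|^2+v\cdot x)$ a.e., with $c\neq0$. On almost every ray the two expressions for $F$ agree for all $r>0$, by continuity. Comparing them gives $\rho(\theta)>0$, $\phi(\theta)=c$, $v\cdot\theta=0$ and $\rho(\theta)=|M\theta|^{-1}$.

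(ii) Let $\alpha=n/2-a>0$, and let $\Delta_uF(x)=e^{nu/2}F(e^ux)$ be the unitary dilation. Define
$$P=\int_0^\infty e^{-\alpha u}\Delta_uF\,du,\qquad Q=\int_0^\infty e^{-\alpha v}\Delta_{-v}G\,dv.$$
Both integrals converge absolutely in $L^2$. Let $P_0,Q_0$ be the positive radial functions obtained when $F=G=e^{-\pi|\cdot|^2}$. Then $\widehat{P_0}=Q_0$.

The phase of $F$ is constant on rays. Hence $|P|$ is obtained from $P_0$ by substituting $U(x)$ for $|x|$. By (6), $\|P\|_2=\|P_0\|_2$, and likewise $\|Q\|_2=\|Q_0\|_2$. Plancherel's theorem gives
$$\operatorname{Re}\int\widehat P\,Q\le\|P_0\|_2\|Q_0\|_2=\int\widehat{P_0}\,Q_0. \tag{10}$$

A change of variables gives $\int\widehat{\Delta_uF}\,\Delta_{-v}G=e^{ns/2}\chi(e^s)$, where $s=v-u$. Since $u+v=|s|+2\min(u,v)$, it follows that
$$\int\widehat P\,Q=\frac1{2\alpha}\int_{\mathbb R}e^{-\alpha|s|}e^{ns/2}\chi(e^s)\,ds.$$
The same formula holds for $P_0,Q_0,\chi_0$. Thus (10) says
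$$\int_0^1D(t)\,t^{n-a}\,\frac{dt}t+\int_1^\infty D(t)\,t^a\,\frac{dt}t\ge0,$$
and both integrals converge absolutely by (7). Now add $\int_0^1D(t)(t^a-t^{n-a})\,dt/t$ to both sides. Its integrand is nonnegative by (i), so (8) follows. ∎

## 3. Proof of Theorem A

Let $0<a<n/2$, and let $f,g$ have norm one in $L^{n/(n-a)}(S^{n-1})$. Write $f=\phi\rho^{n-a}$ with $|\phi|=1$ and $\rho\ge0$. Then $\int\rho^n\,d\sigma=1$, so $(\phi,\rho)$ defines a star Gaussian $F$. Associate $G$ to $g$ in the same way.

With $\kappa=\int_0^\infty e^{-\pi\lambda^2}\lambda^{n-a-1}d\lambda$, we have
$$\kappa f_a(x)=\int_0^\infty F(\lambda x)\,\lambda^{n-a-1}\,d\lambda. \tag{11}$$
The part with $\lambda>1$ converges absolutely in $L^1$, because $a>0$. The part with $\lambda<1$ converges absolutely in $L^2$, because $a<n/2$. Therefore $\widehat{f_a}\in L^\infty+L^2$, and $T_af$ exists.

Since $G\in L^1\cap L^2$, we may take Fourier transforms in (11) and pair with $G$. This gives
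$$\kappa\int\widehat{f_a}\,G=\int_0^\infty\chi(1/\lambda)\,\lambda^{-a-1}d\lambda=\int_0^\infty\chi(t)\,t^a\,\frac{dt}t.$$
The integral on the left converges absolutely. Evaluating it in polar coordinates, using (11) for $g$, we obtain
$$\beta\int(T_af)\,g\,d\sigma=\int_0^\infty\chi(t)\,t^a\,\frac{dt}t,\qquad \beta=n\omega_n\gamma_a\kappa^2>0.$$
Subtract this from the same identity for $f=g=1$ and take real parts:
$$\beta\Big(1-\operatorname{Re}\int(T_af)\,g\,d\sigma\Big)=\int_0^\infty D(t)\,t^a\,\frac{dt}t. \tag{12}$$
The right side is nonnegative by Lemma 1. Taking the supremum over $g$ proves (3).

If $\|T_af\|_{n/a}=1$, choose $g$ so that the left side of (12) vanishes. By (8), $D=0$ on $(0,1)$. Lemma 1(i) then gives $f=c|M\theta|^{a-n}$.

Conversely, for this $f$ a linear change of variables gives
$$T_af=c\,|\det M|^{-1}|M^{-T}\theta|^{-a}. \tag{13}$$
Since $\int|M\theta|^{-n}d\sigma=|\det M|^{-1}$, both sides of (3) equal $|c|\,|\det M|^{a/n-1}$.

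Finally, let $a>n/2$ and suppose $h=T_af$ exists. We may assume $\|h\|_{n/a}<\infty$. Fourier inversion and $\gamma_a\gamma_{n-a}=1$ give $T_{n-a}h(\theta)=f(-\theta)$. Applying the case already proved to $h$ and $n-a$ gives the reverse inequality. Its equality cases follow from (13), which holds for all $0<a<n$. ∎

**Remark.** Theorem A also answers a question in [LMZ] about the Fourier mean bodies $F_aK$ of a convex body $K$. It is shown there that $\rho_{F_aK}^a$ is a constant multiple of $T_a(\rho_{R_{n-a}K}^{n-a})$, where $R_{n-a}K$ is the radial mean body. By Haddad and Ludwig [HL], $|R_{n-a}K|/|K|$ is maximal exactly for ellipsoids. Hence, for every $0<a<n/2$, the quantity $|K|^{1-n/a}|F_aK|$ is maximal exactly for ellipsoids. In [LMZ] this was proved for $a\le1$ with $n/a\in\mathbb N$, and left open for $a>1$.

## 4. Proof of Theorem C

Both volume products are invariant under dilations, so assume $|K|=\omega_n$. The first is invariant under $GL_n(\mathbb R)$. Thus the stated bodies give equality, and it remains to prove the inequalities and the necessity of the equality conditions.

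### Part 1, for $-1<p<0$

Put $a=-p<n/2$ and $f=\rho_K^{n-a}$. Let $f_e$ be the even part of $f$. Polar coordinates and the kernel formula for $T_a$ give $\rho_{\Gamma_p^\circ K}^a=T_af_e$. Therefore
$$\big(|\Gamma_p^\circ K|/\omega_n\big)^{a/n}=\|T_af_e\|_{n/a}\le\|f_e\|_{n/(n-a)}\le\|f\|_{n/(n-a)}=1.$$
In the equality case, strict convexity of the norm gives $f=f_e$. Theorem A then shows that $K$ is a centered ellipsoid.

### Part 1, for $p\ge0$

The case $p\ge1$ is [LZ], so let $0\le p<1$. Choose $s>0$ so that $L=s\,\Gamma_p^\circ K$ has volume $\omega_n$. We must show that $s\ge1$.

Let $X,Y$ be independent random vectors whose densities are the star Gaussians $F=e^{-\pi\|\cdot\|_K^2}$ and $G=e^{-\pi\|\cdot\|_L^2}$. Let $X_0,Y_0$ be independent with density $e^{-\pi|\cdot|^2}$. Put $Z=X\cdot Y$ and $Z_0=X_0\cdot Y_0$. Then
$$D(t)=\mathbb E\cos(2\pi tZ_0)-\mathbb E\cos(2\pi tZ).$$

Write $m_p(Z)=(\mathbb E|Z|^p)^{1/p}$ and $m_0(Z)=\exp\mathbb E\log|Z|$. Polar coordinates give
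$$m_p(X\cdot y)=c\,\|y\|_{\Gamma_p^\circ K}=c\,s\,\|y\|_L,$$
where $c>0$ depends only on $n$ and $p$. By (6), $\|Y\|_L$ has the law of $|Y_0|$. Consequently
$$m_p(Z)=s\,m_p(Z_0). \tag{14}$$

For $0<p<1$, we have $|z|^p=b_p\int_0^\infty(1-\cos2\pi tz)\,t^{-p-1}dt$, where $b_p>0$ and $b_p/p\to1$ as $p\to0$. Hence
$$\mathbb E|Z|^p-\mathbb E|Z_0|^p=b_p\int_0^\infty D(t)\,t^{-p}\,\frac{dt}t.$$
This identity holds for any fixed pair $K,L$ and all $0<p<1$. Moreover $D(t)=O(t^2)$ at zero, since second moments are finite, and $D(t)=O(t^{-n/2})$ at infinity. Dividing by $p$ and letting $p\downarrow0$, with $K,L$ fixed, gives
$$\mathbb E\log|Z|-\mathbb E\log|Z_0|=\int_0^\infty D(t)\,\frac{dt}t.$$

In either case, Lemma 1 with $a=-p$ and (14) give $s\ge1$. If $s=1$, then $D=0$ on $(0,1)$, so $K$ is a centered ellipsoid.

### Part 2

*Case $p>-1$.* For $p\ne0$, the mean of $|x\cdot\eta|^p$ over $\eta\in S^{n-1}\cap\theta^\perp$ is a constant multiple of $[x,\theta]^p$. Thus
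$$\rho_{\Lambda_p^\circ K}^{-p}=R\big(\rho_{\Gamma_p^\circ K}^{-p}\big).$$
At $p=0$ the same relation holds between the logarithms of the radial functions.

Jensen's inequality gives $\rho_{\Lambda_p^\circ K}^n\le R(\rho_{\Gamma_p^\circ K}^n)$. Integrating, we get $|\Lambda_p^\circ K|\le|\Gamma_p^\circ K|\le\omega_n$.

In the equality case, $K$ is a centered ellipsoid, so $\Gamma_p^\circ K=K^\circ$. Equality in Jensen's inequality makes $\rho_{K^\circ}$ constant on every great subsphere. Since $n\ge3$, it is constant, and $K$ is a ball.

*Case $p=-a$ with $1\le a<n/2$.* For $0<a<n-1$, let $\mathcal S_a$ be the operator with kernel proportional to $[\theta,\eta]^{-a}$, normalized by $\mathcal S_a1=1$. Both $\mathcal S_a$ and $R$ are contractions on every $L^r$, $r\ge1$. With $f=\rho_K^{n-a}$, we have $\rho_{\Lambda_p^\circ K}^a=\mathcal S_af$.

The averaging identity above shows that $\mathcal S_a=RT_a$ on even spherical harmonics when $0<a<1$. Both sides vanish on odd harmonics. The eigenvalues of both sides are analytic in $a\in(0,n-1)$, so the identity holds on harmonics throughout this interval. For $a<n/2$ it extends to $L^{n/(n-a)}$ by density and Theorem A. Hence
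$$\|\mathcal S_af\|_{n/a}\le\|T_af\|_{n/a}\le1.$$
In the equality case, $K$ is a centered ellipsoid and $T_af=\rho_{K^\circ}^a$ by (13). Equality in Jensen's inequality for $R$ again forces $K$ to be a ball.

*Case $p=-a$ with $n/2\le a<n-1$.* Now $1<n/a\le n/(n-a)$, so
$$\|\mathcal S_af\|_{n/a}\le\|f\|_{n/a}\le\|f\|_{n/(n-a)}=1.$$
The kernel of $\mathcal S_a$ is positive, so the first inequality is strict unless $f$ is constant. ∎

## 5. Proof of Theorem D

The two forms of the theorem are equivalent, because
$$\|F\|_{q,2}=\omega_n^{\alpha/n}\big\||x|^\alpha F^*\big\|_2,\qquad \|\widehat F\|_{q',2}=\omega_n^{-\alpha/n}\big\||y|^{-\alpha}(\widehat F)^*\big\|_2.$$
By the Hardy–Littlewood rearrangement inequality, removing the stars in (4) can only decrease the left side and increase the right side. So no constant smaller than the sharp Pitt constant $C_\alpha$ is possible.

The main step is to show that
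$$\Big|\int\widehat F\,G\Big|\le C_\alpha\big\||x|^\alpha F^*\big\|_2\,\big\||y|^\alpha G^*\big\|_2 \tag{15}$$
whenever $F,G$ are bounded and the sets $\Omega=\{F\ne0\}$ and $\Omega'=\{G\ne0\}$ have finite measure. The argument is modeled on Schur's test for positive kernels. We identify radial functions with their profiles.

**Step 1: rearrangement.** By Ryff's theorem [BS, Ch. 2, §7], there is a measure-preserving map $\tau:\Omega\to(0,|\Omega|)$ with $|F|=F^\#\circ\tau$ a.e. Put $U=(\tau/\omega_n)^{1/n}$. Then $|F|=F^*(U)$, and $U$ is distributed like $|x|$ on the centered ball of volume $|\Omega|$. In particular,
$$\int_\Omega h(U)\le\int_{\mathbb R^n}h\qquad\text{for radial }h\ge0. \tag{16}$$
Define $V$ on $\Omega'$ from $G$ in the same way.

**Step 2: decomposition of the weights.** Put $a=n/2-\alpha$, $e_\lambda(x)=e^{-\pi\lambda|x|^2}$, and $d\nu=\lambda^{a/2-1}d\lambda$ on $(0,\infty)$. Define
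$$\Phi=\int\lambda^\alpha e_\lambda\,d\nu=\Gamma\Big(\frac{n-a}2\Big)(\pi|x|^2)^{-\frac{n-a}2},\qquad \Psi=\int e_\lambda\,d\nu=\Gamma\Big(\frac a2\Big)(\pi|x|^2)^{-\frac a2}.$$
Then $\Psi/\Phi=C_\alpha|x|^{2\alpha}$. Since $\widehat{e_\lambda}=\lambda^{-n/2}e_{1/\lambda}$, we also have
$$\int\widehat{e_\lambda}\,d\nu=\Phi,\qquad\int\lambda^\alpha\,\widehat{e_\lambda}\,d\nu=\Psi.$$

For $s>0$, let $h_s=\int_s^\infty e_\lambda\,d\nu$. This integral converges absolutely in $L^1\cap L^2$, since $a<n/2$. Define a positive measure $m$ on pairs $(u,v)$ of radial functions, consisting of two families:

* the pairs $(h_s,h_s)$, for $s>0$, with weight $\alpha s^{\alpha-1}ds$;
* the pairs $(e_\lambda,e_\mu)$, for $\lambda>\mu$, with weight $(\lambda^\alpha-\mu^\alpha)\,d\nu(\lambda)\,d\nu(\mu)$.

All the functions $u,v,\hat u,\hat v$ are positive. The identity
$$\lambda^\alpha=\int_0^{\min(\lambda,\mu)}\alpha s^{\alpha-1}ds+(\lambda^\alpha-\mu^\alpha)_+$$
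and Tonelli's theorem give
$$\int u(x)\hat v(y)\,dm=\Phi(x)\Phi(y),\qquad \int uv\,dm=\int\hat u\hat v\,dm=\Phi\Psi. \tag{17}$$

**Step 3: an estimate for each pair.** Put $\phi=F/\Phi(U)$ and $\psi=G/\Phi(V)$. Expressions containing $\phi$ or $\psi$ are taken to vanish outside $\Omega$ or $\Omega'$, respectively. We claim that each pair satisfies
$$\Big|\int\big(\phi\,u(U)\big)^\wedge\,\psi\,\hat v(V)\Big|\le\Big(\int|\phi|^2(uv)(U)\Big)^{1/2}\Big(\int|\psi|^2(\hat u\hat v)(V)\Big)^{1/2}. \tag{18}$$
For $u=v=h_s$, this is the Cauchy–Schwarz inequality and Plancherel's theorem.

For $(u,v)=(e_\lambda,e_\mu)$, take $r=1+\mu/\lambda\in(1,2)$. Then $uv=u^r$, and $\hat u\hat v$ is proportional to both $\hat v^{\,r}$ and $\hat u^{\,r'}$. Equality in Hölder's inequality and in (5) gives
$$N:=\int uv=\int\hat u\hat v=\mathbf A_r^n\|u\|_r\|\hat v\|_r.$$
By (16), the measure $N^{-1}(uv)(U)\,dx$ on $\Omega$ has mass at most one. Since $r<2$,
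$$\|\phi\,u(U)\|_r=\|u\|_r\Big(\frac1N\int|\phi|^r(uv)(U)\Big)^{1/r}\le\|u\|_r\Big(\frac1N\int|\phi|^2(uv)(U)\Big)^{1/2}.$$
In the same way,
$$\|\psi\,\hat v(V)\|_r\le\|\hat v\|_r\Big(\frac1N\int|\psi|^2(\hat u\hat v)(V)\Big)^{1/2}.$$
By (5), the left side of (18) is at most $\mathbf A_r^n\|\phi\,u(U)\|_r\|\psi\,\hat v(V)\|_r$. The constants cancel, which proves (18).

**Step 4: summation.** The first identity in (17) gives
$$F(x)G(y)=\int\phi(x)\,u(U(x))\;\psi(y)\,\hat v(V(y))\,dm.$$
The absolute value of the integrand has total integral $\|F\|_1\|G\|_1$ with respect to $dm\,dx\,dy$. We may therefore integrate against $e^{-2\pi ix\cdot y}$ and use Fubini's theorem. Applying (18), the Cauchy–Schwarz inequality in $m$, and the second identity in (17), we get
$$\Big|\int\widehat F\,G\Big|^2\le\int|F|^2\,\frac\Psi\Phi(U)\ \int|G|^2\,\frac\Psi\Phi(V).$$
Since $\Psi/\Phi=C_\alpha|x|^{2\alpha}$, Step 1 shows that this is (15).

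**Step 5: duality.** Keep $F$ as above. For $\varepsilon>0$, let $H=\widehat F\,\mathbf 1_{\{|\widehat F|>\varepsilon\}}$. This function is bounded and vanishes outside a set of finite measure. Write $|H|=H^*(V)$ as in Step 1.

Put $w(r)=\min(r^{-2\alpha},1/\varepsilon)$ and $G=\overline H\,w(V)$. Since $w$ is nonincreasing, $G^*=H^*w$. Hence
$$J:=\int\widehat F\,G=\int(H^*)^2w<\infty,\qquad \big\||y|^\alpha G^*\big\|_2^2\le J.$$
By (15), $J^{1/2}\le C_\alpha\||x|^\alpha F^*\|_2$. Letting $\varepsilon\downarrow0$ gives (4) for $F$.

For general $F\in L^{q,2}\subset L^1+L^2$, the truncations $F_j=F\,\mathbf 1_{\{1/j<|F|<j\}}$ converge to $F$ in $L^1+L^2$. Along a subsequence $\widehat{F_j}\to\widehat F$ a.e., and so $(\widehat F)^*\le\liminf(\widehat{F_j})^*$. Since $F_j^*\le F^*$, Fatou's lemma completes the proof. ∎

## 6. Stability

This section alone uses a result from a preprint, Christ's refinement of (5) [C, Theorem 1.1]. It states that for each $1<q<2$ there is $c(n,q)>0$ with
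$$\|\widehat F\|_{q'}\le\big(\mathbf A_q^n-c(n,q)\,\varepsilon_q(F)^2\big)\|F\|_q,\qquad \varepsilon_q(F)=\inf_{\gamma\text{ Gaussian}}\frac{\|F-\gamma\|_q}{\|F\|_q}. \tag{19}$$

For $|K|=\omega_n$, let $\delta(K)=\inf_E|K\triangle E|/\omega_n$, where $E$ ranges over centered ellipsoids of volume $\omega_n$.

**Theorem E.** *For $0<a<n/2$ there is $c=c(n,a)>0$ such that every origin-symmetric star body $K$ of volume $\omega_n$ satisfies*
$$\|T_a(\rho_K^{n-a})\|_{n/a}\le1-c\,\delta(K)^2.$$

For $a=1$ and $n\ge3$, this is a quadratic stability estimate for Busemann's intersection inequality.

*Proof.* Let $F=e^{-\pi\|\cdot\|_K^2}$. We first show that $\delta(K)\le24\,\varepsilon_q(F)$.

Take a nonzero Gaussian $\gamma$, and put $\varepsilon=\|F-\gamma\|_q/\|F\|_q$. The unit vectors $F/\|F\|_q$ and $|\gamma|/\|\gamma\|_q$ are within $2\varepsilon$ of each other in $L^q$. By Hölder's inequality, their $q$th powers are within $8\varepsilon$ in $L^1$. These powers are an even probability density $\mu$ and a translate $\zeta(\cdot-z)$ of a centered normal density $\zeta$.

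Since $\mu$ is even, $\|\zeta(\cdot-z)-\zeta(\cdot+z)\|_1\le16\varepsilon$. The $L^1$ distance between translates of $\zeta$ along a fixed direction increases with their separation. Hence $\|\zeta(\cdot-z)-\zeta\|_1\le16\varepsilon$, and $\|\mu-\zeta\|_1\le24\varepsilon$.

The map $x\mapsto x/|x|$ sends $\mu$ to $\rho_K^n\,d\sigma$. It sends $\zeta$ to $\rho_E^n\,d\sigma$ for a centered ellipsoid $E$ of volume $\omega_n$. Therefore
$$\delta(K)\le\int|\rho_K^n-\rho_E^n|\,d\sigma\le24\varepsilon,$$
as claimed.

Now use (19) in place of (5) in (9). For every star Gaussian $G$ and $0<t<1$, this gives $D(t)\ge c_1(t)\,\delta(K)^2$, where $c_1(t)>0$ depends only on $t$ and $n$. For some integer $j$, the set $\{t\in[\frac13,\frac23]:c_1(t)\ge1/j\}$ has positive outer measure. So the middle integral in (8) is at least $c_2(n,a)\,\delta(K)^2$, with $c_2(n,a)>0$. Insert this in (12) and take the supremum over $g$. ∎

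## References

[APPS] R. Adamczak, G. Paouris, P. Pivovarov, P. Simanjuntak, *From intersection bodies to dual centroid bodies: a stochastic approach to isoperimetry*, arXiv:2211.16263.

[B1] W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975), 159–182.

[B2] W. Beckner, *Pitt's inequality and the uncertainty principle*, Proc. Amer. Math. Soc. 123 (1995), 1897–1905.

[BK] G. Bianchi, M. Kelly, *A Fourier analytic proof of the Blaschke–Santaló inequality*, Proc. Amer. Math. Soc. 143 (2015), 4901–4912.

[BS] C. Bennett, R. Sharpley, *Interpolation of Operators*, Academic Press, 1988.

[Bu] H. Busemann, *Volume in terms of concurrent cross-sections*, Pacific J. Math. 3 (1953), 1–12.

[C] M. Christ, *A sharpened Hausdorff–Young inequality*, arXiv:1406.1210.

[H] I. Herbst, *Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$*, Comm. Math. Phys. 53 (1977), 285–294.

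[HL] J. Haddad, M. Ludwig, *Affine Hardy–Littlewood–Sobolev inequalities*, J. Eur. Math. Soc. The statement used here is recalled in the introduction of [LMZ].

[HLXY] Q. Huang, A.-J. Li, D. Xi, D. Ye, *On the sine polarity and the $L_p$-sine Blaschke–Santaló inequality*, arXiv:2206.00185.

[K] A. Koldobsky, *Fourier Analysis in Convex Geometry*, Amer. Math. Soc., 2005.

[KPZ] A. Koldobsky, G. Paouris, M. Zymonopoulou, *Isomorphic properties of intersection bodies*, J. Funct. Anal. 261 (2011), 2697–2716.

[L1] E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983), 349–374.

[L2] E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990), 179–208.

[LMZ] D. Langharst, A. Manui, A. Zvavitch, *On the Fourier mean bodies of a convex body*, arXiv:2601.20117.

[LZ] E. Lutwak, G. Zhang, *Blaschke–Santaló inequalities*, J. Differential Geom. 47 (1997), 1–16.

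[S] G. Sinnamon, *The Fourier transform in weighted Lorentz spaces*, Publ. Mat. 47 (2003), 3–29.

[SW] E. M. Stein, G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces*, Princeton Univ. Press, 1971.

[Y] V. Yaskin, *On a generalization of Busemann's intersection inequality*, arXiv:2208.03882.
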